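\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\title{Absolute Continuity of the Blackwell Measure for\\
Hidden Markov Models with Algebraic Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Blackwell measure of a hidden Markov model (HMM) is the stationary law of the posterior probability of the current state. We find the threshold at which it acquires a density, for all nondegenerate two-state models with positive algebraic parameters. The measure is absolutely continuous when the entropy of the filter updates exceeds their contraction rate, and singular when the entropy is smaller. Absolute continuity was previously known for almost every parameter in a restricted region. Our proof establishes the same threshold for Furstenberg measures of random products of algebraic matrices in $\SL(\R)$. We illustrate the result on the binary symmetric channel.
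\end{abstract}

\section{Introduction}

In a hidden Markov model (HMM), everything that past observations reveal about the current state is contained in the \emph{filter}, the conditional distribution of that state. Prediction, decoding and likelihood evaluation are all built on it \citep{CMR}. Since the filter depends on the data, it is itself random. Its stationary law was introduced by \citet{Blackwell}, who wrote the entropy rate of the observations as an integral against it.

The question of whether this \emph{Blackwell measure} is singular goes back to the same paper, and it is difficult even for two states. Each observation updates the filter by a fractional linear map. The maps contract, which favours a fractal law, but their images may overlap heavily, which favours a density. For a binary Markov chain seen through a binary symmetric channel, \citet{BPS} found a region of singularity by comparing the entropy $h$ with the contraction rate $\chi$. \citet{BK} and \citet{BSSS} obtained absolute continuity for almost every parameter in the part of the region $h>\chi$ where a transversality condition can be checked. That method does not decide any given parameter value.

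The same problem arises when the maps are chosen independently, in which case the stationary law is called the \emph{Furstenberg measure}. \citet{KLP} conjectured that it is always singular when there are finitely many maps. Counterexamples were given by \citet{BPS} and by \citet{Bourgain}, who used a spectral gap for specially constructed algebraic matrices near the identity; see also \citet{BISG}. \citet{HS} proved that for finitely many algebraic matrices the dimension is $\min\{1,h/\chi\}$, which makes $h>\chi$ the expected condition for a density. The closest result that we know is due to \citet{Kittle}. It requires $h/\chi$ to exceed a large quantity that depends on the nondegeneracy and the separation of the matrices.

We prove that $h>\chi$ is enough. For independent products, this holds for every Zariski-dense step distribution on a finitely generated group of algebraic matrices that has an exponential moment in word length. For HMMs, it decides between absolute continuity and singularity for every nondegenerate two-state model with positive algebraic parameters, except when $h=\chi$.

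Section~\ref{sec:model} describes the model and states the result. Section~\ref{sec:products} states the theorem on independent products and reduces it to one estimate, which is proved in Section~\ref{sec:theory}. Section~\ref{sec:discussion} lists the cases that remain open. The appendix contains the results that we quote and the remaining proofs.

\section{The Blackwell Measure}\label{sec:model}

\subsection{The General Model}

Let $(X_t)_{t\in\mathbb Z}$ be a stationary Markov chain on $\{1,2\}$ with transition matrix $\Gamma$. Given the chain, the observations $Y_t$ are independent, take values in a finite set, and satisfy $\Prb(Y_t=y\mid X_t=i)=f_i(y)$. We call the model \emph{positive} if all entries of $\Gamma$ and all $f_i(y)$ are positive, and \emph{algebraic} if they are algebraic numbers. We call it \emph{nondegenerate} if $\det\Gamma\ne0$ and $f_1\ne f_2$. In a degenerate model the filter takes finitely many values.

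The Blackwell measure $Q$ is the law of
\[
\Pi=\Prb(X_0=1\mid Y_0,Y_{-1},\ldots).
\]
On observing $y$, the filter is multiplied by $M_y=\operatorname{diag}(f_1(y),f_2(y))\,\Gamma^\top$ and rescaled. Put
\[
N_y=|\det M_y|^{-1/2}M_y,\qquad G_n=N_{Y_0}N_{Y_{-1}}\cdots N_{Y_{-n+1}}.
\]
We write $H$ for Shannon entropy, with natural logarithms, and $h_Y$ for the entropy rate of $(Y_t)$. The \emph{update entropy} and the \emph{contraction rate} are
\begin{equation}\label{eq:hchi}
h_*=\lim_{n\to\infty}\frac{H(G_n)}{n},\qquad
\chi_*=-2h_Y-\log|\det\Gamma|-\E\log\big(f_1(Y_0)f_2(Y_0)\big).
\end{equation}
The limit exists by subadditivity. We always have $h_*\le h_Y$, with equality if distinct observation strings of the same length give distinct matrices. We say that a measure has dimension $s$ if it is carried by a set of Hausdorff dimension $s$ and vanishes on sets of smaller dimension.

\begin{theorem}\label{thm:hmm}
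Consider a positive, algebraic, nondegenerate two-state HMM.
\begin{enumerate}
\item If $h_*>\chi_*$, then $Q$ is absolutely continuous, and its density is in $L^q$ for some $q>1$.
\item If $h_*<\chi_*$, then $Q$ is singular.
\end{enumerate}
In all cases, $Q$ has dimension $\min\{1,h_*/\chi_*\}$.
\end{theorem}

The first assertion is the main one. The second comes from a classical covering argument \citep{Ledrappier,BPS}.

\subsection{The Binary Symmetric Channel: an Illustration}

Suppose that the chain changes state with probability $p$, and that each state is misreported with probability $\varepsilon$. A simple arithmetic condition then lets us replace $h_*$ by the ordinary entropy rate.

\begin{corollary}\label{cor:bsc}
Let $p,\varepsilon\in(0,1)\setminus\{1/2\}$ be rational. Suppose that some prime occurs in the factorization of $(1-\varepsilon)/\varepsilon$ but not in that of $(1-p)/p$. Then $Q$ is absolutely continuous if
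\begin{equation}\label{eq:bsc}
3h_Y>-\log\big(|1-2p|\,\varepsilon(1-\varepsilon)\big),
\end{equation}
and singular if the opposite strict inequality holds.
\end{corollary}

For example, take $p=0.1$ and $\varepsilon=0.3$. The two ratios are $7/3$ and $9$, so the prime $7$ qualifies. The rate $h_Y$ is at least $H(Y_1\mid X_0)$, the entropy of a Bernoulli$(0.34)$ variable, which exceeds $0.64$. The right side of \eqref{eq:bsc} is $-\log 0.168<1.79$. The filter of this model therefore has a density, although the model is entirely discrete.

Both results are deduced from Theorem~\ref{thm:iid} in Appendix~\ref{app:proofs}.

\section{Random Matrix Products}\label{sec:products}

\subsection{The Independent Case}

Cutting the observations at returns of the hidden chain produces independent matrices, which are words of unbounded length in the $N_y$. We therefore work in the following setting.

Let $K\subset\R$ be a number field, and let $\Lambda\subset\SL(K)$ be a finitely generated group with word length $|\cdot|$. Let $\mu$ be a probability measure on $\Lambda$ such that
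\begin{enumerate}
\item[(A1)] $\sum_g\mu(g)e^{c|g|}<\infty$ for some $c>0$;
\item[(A2)] the group generated by the support of $\mu$ has no finite orbit in $\PP(\C)$, or equivalently is Zariski dense in $\SL$.
\end{enumerate}
Let $A_1,A_2,\ldots$ be independent with law $\mu$, and let $\mu_n$ be the law of $g_n=A_1\cdots A_n$. Set
\[
h=\lim_n\frac{H(\mu_n)}n=\inf_n\frac{H(\mu_n)}n,\qquad
\lambda=\lim_n\frac{\E\log\norm{g_n}}n,\qquad \chi=2\lambda .
\]
Then $\lambda>0$, and there is a unique probability measure $\nu$ on $\PP(\R)$ with $\nu=\sum_g\mu(g)\,g\nu$ (Theorem~\ref{thm:standard}).

\begin{theorem}\label{thm:iid}
If $h>\chi$, then $\nu$ has a density in $L^q$ for some $q>1$. In all cases, $\nu$ has dimension $\min\{1,h/\chi\}$.
\end{theorem}

For finitely supported $\mu$, the dimension formula is due to \citet{HS}. Our argument recovers it along the way.

We identify $\PP(\R)$ with $\R/\pi\mathbb Z$, and represent lines by unit vectors. On $\PP(\C)$ we use the distance $d(z,z')=|\det(z,z')|$, for which $g$ is $\norm g^2$-Lipschitz. Balls $B(x,r)$ are closed. Fix a singular value decomposition of each $g\in\SL(\R)$. Let $\omega(g)$ be the image of the most expanded direction, and let $\omega^-(g)$ be the most contracted direction. The derivative of $g$ on the circle is $g'(x)=\norm{gx}^{-2}$, and the decomposition gives
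\begin{gather}
\norm{gx}\ge\norm g\,d(x,\omega^-(g)),\qquad
d(gx,\omega(g))\le\frac1{\norm g^2\,d(x,\omega^-(g))},\label{eq:E1}\\
d(\omega(uv),\omega(u))\le\frac{\norm v}{\norm u\,\norm{uv}},\label{eq:E2}\\
\norm{u^{-1}v}\le C\left(\frac{\norm u}{\norm v}+\frac{\norm v}{\norm u}
+\norm u\,\norm v\,d(\omega(u),\omega(v))\right).\label{eq:E3}
\end{gather}

\subsection{Pitfalls of Counting Overlaps}

The measure $\nu$ is essentially an average of $e^{hn}$ images of itself, each of width $e^{-\chi n}$. Counting how these images overlap can control the dimension of $\nu$. Such counts lose subexponential factors, however, so they cannot separate a density from a singular measure of dimension one. For that we need cancellation between the fine oscillations of overlapping images.

We group together matrices $g,\tilde g$ for which $g^{-1}\tilde g$ is bounded. An average over one group cancels oscillations if the group is not concentrated near a coset of a proper subgroup, at any scale. An individual group is hard to describe. But only the groups of nearly maximal mass matter, and for these the surplus entropy of the last $k$ factors rules out concentration at scale $e^{-Ck}$.

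\subsection{A Self-Improving Estimate}

Say that $\nu$ \emph{has exponent} $s\in[0,1]$ if for every $\delta>0$ there is $c>0$ such that
\begin{equation}\label{eq:exponent}
\nu\{x:\nu(B(x,r))>r^{s-\delta}\}\le r^c\qquad\text{for all small }r.
\end{equation}
The exponents of $\nu$ form a closed interval containing $0$. Fix a smooth even probability density $\phi$ supported in $[-1,1]$, and put $\phi_r(x)=\phi(x/r)/r$.

\begin{proposition}\label{prop:main}
Suppose that $\nu$ has exponent $s$ and that $s\chi<h$. There are $\eta,c>0$ such that for every small $r$ there is a measure $0\le\nu_r\le\nu$, of mass at least $1-r^c$, with
\[
\norm{(\phi_r-\phi_{2r})*\nu_r}_2^2\le r^{s-1+\eta}.
\]
\end{proposition}

The idea of using surplus entropy to improve a supposedly optimal exponent comes from \citet{Hochman} and \citet{Shmerkin19}. \citet{Shmerkin14} showed, for convolutions, that full dimension and a small power gain together give a density.

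\begin{proof}[Proof of Theorem~\ref{thm:iid}]
Let $s$ be the largest exponent of $\nu$, and suppose that $s<\min\{1,h/\chi\}$. Apply Proposition~\ref{prop:main}, decreasing $\eta$ so that $\theta=1-s-\eta>0$. Given a small $r$, choose $N$ with $r^\theta\le2^Nr<2r^\theta$ and write
\[
\phi_r*\nu=\phi_{2^Nr}*\nu+\sum_{i=0}^{N-1}(\phi_{2^ir}-\phi_{2^{i+1}r})*\nu .
\]
The first term has $L^2$ norm at most $Cr^{-\theta/2}$. Splitting each of the others by the proposition gives
\[
\phi_r*\nu=F_1+F_2,\qquad \norm{F_1}_2\le Cr^{-\theta/2},\qquad \norm{F_2}_1\le Cr^{c\theta}.
\]
Let $E=\{x:\nu(B(x,r))>r^{s+\eta/2}\}$. At most $r^{-s-\eta/2}$ disjoint $r$-balls have centres in $E$, so the $r$-neighbourhood $E'$ of $E$ has length at most $Cr^{1-s-\eta/2}$. Hence
\[
\nu(E)\le\int_{E'}\phi_r*\nu\le|E'|^{1/2}\norm{F_1}_2+\norm{F_2}_1\le Cr^{\eta/4}+Cr^{c\theta}.
\]
Thus $s+\eta/2$ is an exponent, a contradiction. So $s\ge\min\{1,h/\chi\}$. By the Borel--Cantelli lemma and the mass distribution principle, $\nu$ vanishes on sets of dimension less than $s$.

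If $h>\chi$, the proposition now applies with $s=1$. It gives $\norm{(\phi_r-\phi_{2r})*\nu}_1\le Cr^{c'}$ for some $c'>0$. The same function is bounded by $C/r$, so its $L^q$ norm is at most a positive power of $r$ when $q>1$ is close to $1$. Summing over dyadic $r$ shows that $\phi_{2^{-j}}*\nu$ converges in $L^q$. The limit is a density for $\nu$.

It remains to bound the dimension from above. Fix a small $\epsilon>0$. By the Shannon theorem for random walks \citep{KV}, there are sets of at most $e^{(h+\epsilon)n}$ matrices whose $\mu_n$-mass tends to one. We may assume that these matrices satisfy $\norm g^2\ge e^{(\chi-\epsilon)n}$. Let $U_n$ be the union of the corresponding balls $B(\omega(g),e^{-(\chi-2\epsilon)n})$. Then $\nu(U_n)\to1$ by \eqref{eq:E1} and \eqref{eq:holder}. The set $\limsup U_n$ has full measure and dimension at most $(h+\epsilon)/(\chi-2\epsilon)$. Let $\epsilon\to0$.
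\end{proof}

\section{Theoretical Results}\label{sec:theory}

In this section we prove Proposition~\ref{prop:main}. Section~\ref{sub:operator} turns nonconcentration into cancellation, Section~\ref{sub:overlaps} proves nonconcentration for the overlaps, and Section~\ref{sub:measure} combines the two.

\subsection{Analysis of the Averaging Operator}\label{sub:operator}

Let $\hat\psi_j$ be the coefficients of $\psi$ in the orthonormal basis $e_j=\pi^{-1/2}e^{2ijx}$, and let $\norm\psi_{H^{\pm1}}^2=\sum_j(1+j^2)^{\pm1}|\hat\psi_j|^2$. The next statement is a single-scale form of the restricted spectral gap of \citet{Bourgain} and \citet{BISG}. Its proof follows the method of \citet{BG}.

\begin{proposition}\label{prop:gap}
For every $R\ge1$ and $\kappa>0$ there is $\tau>0$ such that the following holds for all small $t$. Let $\sigma$ be a probability measure on $\{a\in\SL(\R):\norm a\le R\}$ with
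\begin{equation}\label{eq:nc}
\sigma\{a:d(a\zeta,\zeta')\le\rho\}\le t^{-\tau}\rho^\kappa
\qquad\text{for all }\zeta,\zeta'\in\PP(\C)\text{ and }\rho\ge t^2 .
\end{equation}
If $\norm\psi_{H^1}\le t^{-1}$ and $\norm\psi_{H^{-1}}\le t$, then $\norm{\int\psi\circ a\,d\sigma(a)}_2\le t^\tau$.
\end{proposition}

\begin{proof}
Note that $\norm\psi_2\le1$. Let $U(g)\psi=((g^{-1})')^{1/2}\,\psi\circ g^{-1}$, a unitary representation of $\PSL(\R)$. Then $\psi(ax)=\norm{ax}\,(U(a^{-1})\psi)(x)$. The Fourier coefficients of $x\mapsto\norm{ax}$ are $O((1+j^2)^{-1})$, uniformly for $\norm a\le R$. After expanding this factor, it suffices to bound $\norm{T\psi}_2$ by a fixed power of $t$, where
\[
T=\int c(a)\,U(a^{-1})\,d\sigma(a),\qquad |c|\le1 .
\]

\emph{Flattening.} Let $m$ be the law in $\PSL(\R)$ of $a_1a_2^{-1}$, where $a_1,a_2$ are independent with law $\sigma$. It is symmetric. Conditioning on all factors but the leftmost shows that every convolution power of $m$ satisfies \eqref{eq:nc}. A proper closed connected subgroup of $\PSL(\R)$ is solvable, so it fixes some $\zeta\in\PP(\C)$. A bounded element within distance $\rho$ of that subgroup moves $\zeta$ by $O(\rho)$.

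Let $\gamma$ be given by Theorem~\ref{thm:flat} for $\alpha=1/12$ and our $\kappa$. Take $\tau\le\gamma$ and $u=t^2$. For small $t$, the subgroup hypothesis of that theorem then holds for any fixed power of $m$. The norms $\norm{m^{*j}*P_u}_2$ are nonincreasing in $j$ and at most $Cu^{-3/2}$. Applying the theorem at most $\lceil2/\gamma\rceil$ times gives
\begin{equation}\label{eq:flat}
\norm{m^{*N}*P_u}_2\le u^{-1/12}=t^{-1/6},\qquad N=2^{\lceil2/\gamma\rceil}.
\end{equation}

\emph{Matrix coefficients.} We claim that for every compact $\mathcal K\subset\PSL(\R)$,
\begin{equation}\label{eq:mix}
\int_{\mathcal K}|\langle U(g)\psi,\psi\rangle|^2\,dg\le C_{\mathcal K}\,t^{2/3}.
\end{equation}
Write $g=k_1a_yk_2$ with $k_1,k_2$ rotations and $a_y=\operatorname{diag}(e^y,e^{-y})$, where $0\le y\le y_{\mathcal K}$. Haar measure is proportional to $\sinh(2y)\,dk_1\,dy\,dk_2$. The average of the integrand over $k_1$ and $k_2$ is
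\[
\sum_{j,l}|\hat\psi_j|^2\,|\hat\psi_l|^2\,|\langle U(a_y)e_j,e_l\rangle|^2 .
\]
The last inner product is an oscillatory integral with phase $2j\,a_y^{-1}(x)-2lx$, and $(a_y^{-1})'(x)=(\cosh2y-\sinh2y\cos2x)^{-1}$. The third derivative of $a_y^{-1}$ is at least $cy$ in absolute value near the zeros of $\sin2x$, and the second derivative is at least $cy$ in absolute value elsewhere. Van der Corput's lemma bounds the inner product by $C\min\{1,(|j|y)^{-1/3}\}$. Integrating in $y$ and using H\"older's inequality bounds the left side of \eqref{eq:mix} by
\[
C\sum_j(1+j^2)^{-1/3}|\hat\psi_j|^2\le C\norm\psi_{H^{-1}}^{2/3}\norm\psi_2^{4/3}\le Ct^{2/3}.
\]

\emph{Conclusion.} We have $(T^*T)^N=\int U(g)\,dm'(g)$ for a complex measure with $|m'|\le m^{*N}$. The Lie algebra acts by first-order differential operators, so replacing $m'$ by $m'*P_u$ changes the image of $\psi$ by at most $Cu\norm\psi_{H^1}\le Ct$ in $L^2$. By the spectral theorem, the Cauchy--Schwarz inequality, \eqref{eq:flat} and \eqref{eq:mix},
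\[
\norm{T\psi}_2^{2N}\le\langle(T^*T)^N\psi,\psi\rangle\le Ct+Ct^{-1/6}t^{1/3}\le Ct^{1/6}.
\]
Any positive $\tau<\min\{\gamma,1/(12N)\}$ will do.
\end{proof}

\subsection{Analysis of the Overlaps}\label{sub:overlaps}

Algebraicity enters only through the next two lemmas, which are proved in Appendix~\ref{app:proofs}. Let $\Xi$ be the set of points of $\PP(\C)$ of degree at most two over $K$. For $\xi\in\Xi$, put $p_{n,\xi}(\xi')=\Prb(g_n\xi=\xi')$. The first lemma says that the image of a single point retains all the entropy of the product.

\begin{lemma}\label{lem:orbit}
For every $\epsilon>0$ there is $c>0$ such that, for all large $n$,
\[
\sup_{\xi\in\Xi}\ \Prb\big(p_{n,\xi}(g_n\xi)>e^{-(h-\epsilon)n}\big)\le e^{-cn}.
\]
\end{lemma}

By (A1), we can fix $L$ such that $\Prb(|g_k|>Lk)$ decays exponentially. Fix also $\xi_*\in\PP(K)$. Let $\Xi_k\subset\Xi$ consist of $\xi_*$ and the fixed points of all $g\in\Lambda\setminus\{\pm I\}$ with $|g|\le2Lk$. Then $\#\Xi_k\le e^{C_0k}$ for some $C_0$.

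\begin{lemma}\label{lem:liouville}
There are $C_1,C_2$ such that the following holds for all $k\ge1$. Distinct points of $\Xi_k$ are more than $2e^{-C_1k}$ apart. If $g\in\Lambda\setminus\{\pm I\}$, $|g|\le2Lk$ and $d(g\zeta,\zeta)\le e^{-C_2k}$, then $g$ has a fixed point within $e^{-C_1k}$ of $\zeta$.
\end{lemma}

From now on, $s$ is as in Proposition~\ref{prop:main} and $\epsilon_0=(h-s\chi)/2$. Let $c_0$ be the constant of Lemma~\ref{lem:orbit} for $\epsilon_0$. Fix $\beta\in(0,1)$ with $C_0\beta<c_0/2$, and write $k'=\lceil\beta k\rceil$.

Let $\delta>0$ be small; it will be chosen last. We write $A\lesssim B$ if $A\le e^{C\delta n}B$ for all large $n$, where $C$ \emph{does not depend on $\delta$}. Put $\rho_j=e^{-\chi j+4\delta n}$, and let $v_k=A_{n-k+1}\cdots A_n$, so that $g_n=g_{n-k}v_k$. We call the word $(A_1,\ldots,A_n)$ \emph{good} if the following conditions hold.
\begin{enumerate}
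\item[(G1)] For $0\le j\le n$, both $\log\norm{g_j}$ and $\log\norm{v_j}$ are within $\delta n$ of $\lambda j$.
\item[(G2)] For $0\le j\le n$, we have $\nu(B(\omega(g_n),3\rho_j))\le e^{-s\chi j+(6+\chi)\delta n}$.
\item[(G3)] For $\beta\delta n\le k\le n$, we have $|v_k|\le Lk$, and $p_{k,\xi}(v_k\xi)\le e^{-(h-\epsilon_0)k}$ for all $\xi\in\Xi_{k'}$.
\end{enumerate}
By \eqref{eq:E1} and \eqref{eq:holder}, for large $n$ and any $u\in\SL(\R)$,
\begin{equation}\label{eq:half}
\log\norm u\ge\lambda j-\delta n\quad\Longrightarrow\quad (u\nu)\big(B(\omega(u),\rho_j)\big)\ge\tfrac12 .
\end{equation}

\begin{lemma}\label{lem:good}
For fixed $\delta$, the probability that the word is not good decays exponentially in $n$.
\end{lemma}

\begin{proof}
For (G1), use (A1) when $j/n$ is below a small constant, and Theorem~\ref{thm:standard} otherwise. For (G3), use Lemma~\ref{lem:orbit} and a union bound over $\Xi_{k'}$, which the choice of $\beta$ permits.

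Condition (G2) is trivial when $\chi j\le5\delta n$. For other $j$ we have $\rho_j\le e^{-\delta n}$, and the bound in (G2) is at least $(4\rho_j)^{s-\delta}$ for large $n$. Let $Z\sim\nu$ be independent of the word, so that $g_nZ\sim\nu$. If (G1) holds and (G2) fails at $j$, then \eqref{eq:half} shows that
\[
\nu(B(g_nZ,4\rho_j))>(4\rho_j)^{s-\delta}
\]
with conditional probability at least $1/2$. By \eqref{eq:exponent}, such words have probability at most $2(4e^{-\delta n})^c$.
\end{proof}

Choose a maximal $1$-separated set in $\SL(\R)$ for a left-invariant Riemannian metric, and partition the group into its Voronoi \emph{cells}. Each cell contains an open ball of radius $1/2$, and there is a constant $R$ with $\norm{g^{-1}\tilde g}\le R$ whenever $g,\tilde g$ share a cell. We consider only cells $D$ that contain the product of a good word, and we fix one such product $g_D\in D$. Define
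\[
\sigma_D(\cdot)=\Prb\big(\text{the word is good},\ g_n\in D,\ g_D^{-1}g_n\in\cdot\,\big),
\]
and let $m_D$ be its total mass. Thus $\sum_Dm_D\le1$. The next estimate is the central step of the proof.

\begin{proposition}\label{prop:overlap}
There is $\kappa>0$, independent of $\delta$, such that uniformly in $D$, in $\zeta,\zeta'\in\PP(\C)$ and in $\rho\ge e^{-3\chi n}$,
\[
m_D\lesssim e^{-s\chi n}\qquad\text{and}\qquad
\sigma_D\{a:d(a\zeta,\zeta')\le\rho\}\lesssim e^{-s\chi n}\rho^\kappa .
\]
\end{proposition}

\begin{proof}
\emph{Prefixes.} Consider a good word with $g_n\in D$. By \eqref{eq:E2} and (G1),
\[
d(\omega(g_j),\omega(g_n))\le\rho_j,\qquad d(\omega(g_n),\omega(g_D))\le\rho_n\le\rho_j .
\]
By \eqref{eq:half}, $g_j\nu$ therefore gives mass at least $1/2$ to $B(\omega(g_D),3\rho_j)$. Since $\nu=\E[g_j\nu]$, and since (G2) holds for $g_D$,
\begin{equation}\label{eq:prefix}
\Prb\big((A_1,\ldots,A_j)\text{ extends to a good word with product in }D\big)\lesssim e^{-s\chi j}.
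\end{equation}
Taking $j=n$ proves the bound on $m_D$.

\emph{Suffixes.} Fix $C_3\ge3\chi$ such that $2R^2e^{-C_3k}\le e^{-C_2k}$ for all $k\ge1$. Let $\delta n\le k\le n$, and let $\mathcal W$ be the set of good words with
\[
g_n\in D,\qquad d(g_D^{-1}g_n\zeta,\zeta')\le e^{-C_3k}.
\]
Let $\ell\in\{k,k'\}$. Suppose that two words in $\mathcal W$ share their first $n-\ell$ letters, and that their last $\ell$ letters have products $v$ and $\tilde v$. If $a,\tilde a$ are the corresponding values of $g_D^{-1}g_n$, then $\tilde v^{-1}v=\tilde a^{-1}a$. This element moves $\zeta$ by at most $e^{-C_2k}$ and has word length at most $2L\ell$. By Lemma~\ref{lem:liouville},
\begin{equation}\label{eq:alternative}
\tilde v^{-1}v=\pm I,\quad\text{or}\quad
\tilde v^{-1}v\text{ fixes a point of }\Xi_\ell\cap B(\zeta,e^{-C_1k}).
\end{equation}
There are two cases.
\begin{itemize}
\item If $B(\zeta,e^{-C_1k})$ contains a point $\xi\in\Xi_{k'}$, take $\ell=k$. The ball contains no other point of $\Xi_k$, so \eqref{eq:alternative} gives $v\xi=\tilde v\xi$.
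\item Otherwise, take $\ell=k'$ and $\xi=\xi_*$. Now \eqref{eq:alternative} gives $v=\pm\tilde v$, so again $v\xi=\tilde v\xi$.
\end{itemize}
In both cases, the first $n-\ell$ letters of a word in $\mathcal W$ determine $v_\ell\xi$, and (G3) applies to the pair $(\ell,\xi)$. Given these letters, the conditional probability of $\mathcal W$ is thus at most $e^{-(h-\epsilon_0)\ell}$. Together with \eqref{eq:prefix}, this yields
\[
\Prb(\mathcal W)\lesssim e^{-s\chi(n-\ell)}e^{-(h-\epsilon_0)\ell}
=e^{-s\chi n}e^{-\epsilon_0\ell}\le e^{-s\chi n}e^{-\epsilon_0\beta k}.
\]

Put $\kappa=\epsilon_0\beta/C_3$. For $e^{-3\chi n}\le\rho\le1$, take $k=\lfloor\log(1/\rho)/C_3\rfloor\le n$. If $k\ge\delta n$, the last display gives the assertion. If $k<\delta n$, or if $\rho>1$, then $1\lesssim\rho^\kappa$ and the bound on $m_D$ suffices.
\end{proof}

\subsection{Analysis of the Stationary Measure}\label{sub:measure}

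\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $\tau$ be given by Proposition~\ref{prop:gap} for the $R$ and $\kappa$ above. It does not depend on $\delta$. Given a small $r$, put
\[
n=\left\lceil\frac{\log(1/r)}{2\chi}\right\rceil,\qquad t=re^{\chi n}.
\]
Then $t$, $r^{1/2}$ and $e^{-\chi n}$ agree up to constant factors.

\emph{Step 1: the measure $\nu_r$.} Let $\nu^\circ$ be the restriction of $\nu$ to $\{x:\nu(B(x,t))\le t^{s-\delta}\}$. For each cell, choose a smooth function $0\le\vartheta_D\le1$ which vanishes on $B(\omega^-(g_D),e^{-\delta n})$, equals one outside the ball of twice that radius, and satisfies $|\vartheta_D'|\lesssim1$. Set
\[
\nu_r=\sum_Dg_D\Big(\vartheta_D\int a\nu^\circ\,d\sigma_D(a)\Big).
\]
Stationarity gives $\nu_r\le\nu$. The missing mass comes from bad words, from $\nu-\nu^\circ$, and from the cutoffs. These are exponentially small in $n$ by Lemma~\ref{lem:good}, \eqref{eq:exponent} and \eqref{eq:holder}, respectively. Hence $\nu_r$ has mass at least $1-r^c$, where $c>0$ depends on $\delta$.

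\emph{Step 2: test functions.} Let $\norm F_2=1$. There is a fixed smooth $w$, supported in $[-2,2]$, such that $\phi_r-\phi_{2r}$ is the derivative of $w(\cdot/r)$. Put $\Phi=w(\cdot/r)*F$. Since $\phi$ is even,
\begin{equation}\label{eq:dual}
\int F\cdot\big((\phi_r-\phi_{2r})*\nu_r\big)\,dx=\int\Phi'\,d\nu_r=\sum_D\int\Psi_D\,d\nu^\circ,
\end{equation}
where
\[
\psi_D=\vartheta_D\cdot(\Phi'\circ g_D),\qquad \Psi_D=\int\psi_D\circ a\,d\sigma_D(a).
\]
Let $J_D=B(\omega(g_D),\rho_n)$ and $b_D=e^{\chi n/2}\norm F_{L^2(J_D)}$. By \eqref{eq:E1} and (G1), $J_D$ contains the $2r$-neighbourhood of $g_D(\operatorname{supp}\vartheta_D)$. On $\operatorname{supp}\vartheta_D$ we also have
\[
g_D'\lesssim e^{-\chi n},\qquad 1/g_D'+|(1/g_D')'|\lesssim e^{\chi n}.
\]
Young's inequality and a change of variables give $\norm{\Phi^{(i)}\circ g_D}_{L^2(\operatorname{supp}\vartheta_D)}\lesssim r^{1-i}b_D$ for $i=0,1,2$. It follows that
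\begin{equation}\label{eq:sobolev}
\norm{\psi_D}_2\lesssim b_D,\qquad\norm{\psi_D}_{H^1}\lesssim b_D/t,\qquad\norm{\psi_D}_{H^{-1}}\lesssim tb_D .
\end{equation}
The last bound uses the identity
\[
\psi_D=\Big(\frac{\vartheta_D}{g_D'}\,\Phi\circ g_D\Big)'-\Big(\frac{\vartheta_D}{g_D'}\Big)'\,\Phi\circ g_D .
\]

If $J_D$ meets $J_{\tilde D}$, then $\norm{g_D^{-1}g_{\tilde D}}\lesssim1$ by \eqref{eq:E3}. The set $\{\norm g\le M\}$ has Haar measure $O(M^2)$, and the cells have measure bounded below. Each point therefore lies in $\lesssim1$ of the arcs $J_D$, and so
\begin{equation}\label{eq:sumb}
\sum_Db_D^2\lesssim e^{\chi n}.
\end{equation}

\emph{Step 3: cancellation within a cell.} Call $D$ \emph{heavy} if $m_D\ge e^{-s\chi n}t^{\tau/2}$. If $\delta$ is small enough, Proposition~\ref{prop:overlap} shows that $\sigma_D/m_D$ satisfies \eqref{eq:nc} for every heavy cell. Put $q_D=t^\tau$ for heavy cells and $q_D=1$ for the others. Composition with $a$ is uniformly bounded on $L^2$ and $H^1$ for $\norm a\le R$. Hence \eqref{eq:sobolev} and Proposition~\ref{prop:gap} give
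\[
\norm{\Psi_D}_2\lesssim q_Dm_Db_D,\qquad\norm{\Psi_D'}_2\lesssim m_Db_D/t .
\]
Divide the circle into arcs $I$ with lengths between $t/2$ and $t$. Each has $\nu^\circ(I)\le t^{s-\delta}$, so $\sum_I\nu^\circ(I)^2\lesssim t^s$. Moreover,
\[
\sum_I\sup_I|\Psi_D|^2\le\frac2t\norm{\Psi_D}_2^2+2\norm{\Psi_D}_2\norm{\Psi_D'}_2\lesssim\frac{q_Dm_D^2b_D^2}t .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cell}
\Big|\int\Psi_D\,d\nu^\circ\Big|\lesssim t^{(s-1)/2}q_D^{1/2}m_Db_D .
\end{equation}

\emph{Step 4: summation.} Every cell, heavy or not, satisfies $q_Dm_D\lesssim e^{-s\chi n}t^{\tau/2}$. Hence $\sum_Dq_Dm_D^2\lesssim e^{-s\chi n}t^{\tau/2}$. Insert \eqref{eq:cell} into \eqref{eq:dual}, apply the Cauchy--Schwarz inequality with \eqref{eq:sumb}, and take the supremum over $F$. We obtain
\[
\norm{(\phi_r-\phi_{2r})*\nu_r}_2^2\lesssim t^{s-1}e^{(1-s)\chi n}t^{\tau/2}=r^{s-1}t^{\tau/2}.
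\]
Since $t$ is comparable to $r^{1/2}$, a sufficiently small $\delta$ gives the proposition with $\eta=\tau/8$.
\end{proof}

\section{Discussion}\label{sec:discussion}

For two-state HMMs with positive algebraic parameters, the covering argument for singularity is sharp: any surplus of entropy over contraction produces a density. No transversality condition is needed, and the matrices need not be close to the identity.

Three cases remain open. At the critical value $h_*=\chi_*$, the measure has dimension one, but we do not decide whether it has a density. For transcendental parameters, our proofs of Lemmas~\ref{lem:orbit} and~\ref{lem:liouville} do not apply, so the theorem does not contain the almost-everywhere results of \citet{BK} and \citet{BSSS}. Finally, with three or more hidden states the filter can contract at different rates in different directions, and the grouping of Section~\ref{sub:overlaps} would have to account for each of them.

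\appendix
\section{Appendix}

\subsection{Quoted Results}

The first statement collects classical results of Furstenberg, Le Page and Guivarc'h. For local fields, see \citet[Chapters 4, 13 and 14]{BQ}. We use the Euclidean norm over $\R$ and $\C$, and the maximum norm over other local fields.

\begin{theorem}\label{thm:standard}
Let $\mathbb F$ be a local field of characteristic zero. Let $\mu$ be a probability measure on $\SL(\mathbb F)$ with $\int\norm g^c\,d\mu<\infty$ for some $c>0$, whose support generates a Zariski-dense subgroup. There is $\lambda_{\mathbb F}\ge0$ such that, for every $\epsilon>0$, the probabilities
\[
\Prb\big(|\log\norm{g_n}-\lambda_{\mathbb F}n|>\epsilon n\big),\qquad
\sup_{\norm x=1}\Prb\big(|\log\norm{g_nx}-\lambda_{\mathbb F}n|>\epsilon n\big)
\]
decay exponentially in $n$. If $\mathbb F=\R$, then $\lambda_\R>0$, the stationary measure $\nu$ on $\PP(\R)$ is unique, and there are $C,c>0$ with
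\begin{equation}\label{eq:holder}
\nu(B(x,r))\le Cr^c\qquad\text{for all }x\text{ and }r>0.
\end{equation}
\end{theorem}

The second is the $\ell^2$-flattening lemma of \citet[Section 4]{BISG}, which rests on \citet{dS} and \citet{BdS}. Give $\PSL(\R)$ the Hilbert--Schmidt distance of its adjoint representation. Let $P_u$ be the normalized indicator of the $u$-ball about the identity, and let $H^{(\rho)}$ be the $\rho$-neighbourhood of a subgroup $H$. The original lemma allows the support to grow like a small power of $1/u$. We only need it to stay in a fixed compact set.

\begin{theorem}\label{thm:flat}
Given $\alpha,\kappa>0$, there is $\gamma>0$ such that the following holds for every compact $\mathcal K\subset\PSL(\R)$ and all sufficiently small $u>0$. Let $m$ be a symmetric probability measure on $\mathcal K$ with $\norm{m*P_u}_2\ge u^{-\alpha}$. Suppose that $(m*m)(H^{(\rho)})\le u^{-\gamma}\rho^\kappa$ for all $\rho\ge u$ and all proper closed connected subgroups $H$. Then
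\[
\norm{m*m*P_u}_2\le u^\gamma\norm{m*P_u}_2 .
\]
\end{theorem}

We also use two elementary facts about logarithmic heights \citep[Chapter 1]{BoGu}. The number of elements of $K$ of height at most $T$ is at most $e^{C(T+1)}$. A nonzero algebraic number of bounded degree and height at most $T$ has absolute value at least $e^{-CT}$ (Liouville's inequality).

\subsection{Proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:orbit}]
The argument is a quantitative form of ray approximation \citep{Kaimanovich}: the point $g_n\xi$ nearly determines the path of the walk. Let $S$ be a finite set of places of $K$, containing the archimedean ones, outside which all entries of $\Lambda$ are integral. Extend each $v\in S$ to $\overline{\mathbb Q}$. The completion $K_v$ has finitely many quadratic extensions, so $\Xi$ embeds in $\PP(\mathbb F_v)$ for a single local field $\mathbb F_v$. Theorem~\ref{thm:standard} applies over $\mathbb F_v$; let $\lambda_v$ be the resulting exponent.

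Fix a block length $m$. For $b\in\Lambda$ and $\xi\in\Xi$, with $x_v$ a $v$-unit vector on $\xi$, put
\[
\Delta(b,\xi)=\sum_{v\in S}\Big(\big|\log\norm b_v-\lambda_vm\big|+\big|\log\norm{bx_v}_v-\lambda_vm\big|\Big).
\]
We claim that for all $\xi'\in\Xi$ and $T\ge0$,
\begin{equation}\label{eq:count}
\#\{b\in\Lambda:\Delta(b,b^{-1}\xi')\le T\}\le e^{C(T+1)},
\end{equation}
where $C$ does not depend on $m$. Let $b,\tilde b$ belong to this set, and fix $v\in S$. Multiply both on the left by an isometry in $\SL(\mathbb F_v)$ that takes $\xi'$ to the first axis, and multiply each on the right by a suitable isometry. They become
\[
\begin{pmatrix}x&y\\0&1/x\end{pmatrix},\qquad
\begin{pmatrix}\tilde x&\tilde y\\0&1/\tilde x\end{pmatrix},
\]
where $|x|_v,|\tilde x|_v\ge e^{\lambda_vm-T}$ and all entries have absolute value at most $e^{\lambda_vm+T}$. Up to isometries, the entries of $b^{-1}\tilde b$ are $\tilde x/x$, $\tilde y/x-y/\tilde x$, $0$ and $x/\tilde x$. Thus $\norm{b^{-1}\tilde b}_v\le4e^{2T}$ for every $v\in S$. The entries of $b^{-1}\tilde b\in\Lambda$ therefore have height $O(T+1)$, which proves \eqref{eq:count}.

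We have $\Delta(g_m,\xi)\le C\sum_{i\le m}(1+|A_i|)$. Together with Theorem~\ref{thm:standard}, this gives $\sup_\xi\E\Delta(g_m,\xi)=o(m)$. Given $\epsilon_1>0$, fix $m\ge1/\epsilon_1$ for which this supremum is at most $\epsilon_1m/2$. Write $g_n=b_1\cdots b_Nb'$, where the $b_j$ are consecutive blocks of length $m$ and $b'$ is shorter. Put $\xi_N=b'\xi$ and $\xi_{j-1}=b_j\xi_j$, so that $\xi_0=g_n\xi$. Let $\mathcal E$ be the event that
\[
\sum_{j=1}^N\Delta(b_j,\xi_j)\le\epsilon_1n\qquad\text{and}\qquad
\prod_{j=1}^N\mu_m(b_j)\le e^{-(h-2\epsilon_1)n}.
\]
Given the later blocks, $\Delta(b_j,\xi_j)$ has mean at most $\epsilon_1m/2$ and a uniformly bounded exponential moment. The variables $-\log\mu_m(b_j)$ are independent and nonnegative, with common mean $H(\mu_m)\ge hm$. Chernoff's bound gives $\Prb(\mathcal E^c)\le e^{-cn}$ for large $n$, uniformly in $\xi$.

Now fix $\xi'$, and count the sequences $(b_1,\ldots,b_N)$ that can occur on $\mathcal E\cap\{\xi_0=\xi'\}$. The integers $T_j=\lceil\Delta(b_j,\xi_j)\rceil$ sum to at most $2\epsilon_1n$, so they can be chosen in at most $2^{3\epsilon_1n}$ ways. Given $T_j$ and $\xi_{j-1}$, \eqref{eq:count} leaves at most $e^{C(T_j+1)}$ choices for $b_j$, and $b_j$ then determines $\xi_j$. Hence
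\[
\Prb(\mathcal E,\ g_n\xi=\xi')\le e^{-(h-C'\epsilon_1)n},
\]
where $C'$ does not depend on $\epsilon_1$. At most $e^{(h-\epsilon)n}$ points $\xi'$ have $p_{n,\xi}(\xi')>e^{-(h-\epsilon)n}$. Their total probability is at most $e^{-cn}+e^{-(\epsilon-C'\epsilon_1)n}$, and we take $\epsilon_1=\epsilon/(2C')$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:liouville}]
If $|g|\le2Lk$, the entries of $g$ have height $O(k)$. For $g\ne\pm I$, the fixed points of $g$ are the roots of the nonzero quadratic form $z\mapsto\det(gz,z)$. They have bounded degree and height $O(k)$, so Liouville's inequality gives the separation.

Factor the form as $c_g\det(z,z_1)\det(z,z_2)$ with unit vectors $z_1,z_2$. Liouville's inequality, applied to a nonzero coefficient, gives $|c_g|\ge e^{-Ck}$. Since also $\norm g\le e^{Ck}$, we obtain
\[
d(\zeta,z_1)\,d(\zeta,z_2)\le e^{2Ck}d(g\zeta,\zeta).
\]
The second assertion follows with $C_2=2C+2C_1$.
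\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hmm}]
The determinants of the $M_y$ all have the same sign. The products $N_yN_z$ therefore generate a subgroup $\Lambda$ of $\SL(K)$ for some real number field $K$. Let $T_0<T_1<\cdots$ be the even integers $t\ge0$ with $X_{-t}=1$, and put
\[
A_k=G_{T_{k-1}}^{-1}G_{T_k}.
\]
By the strong Markov property of the reversed chain, the $A_k$ are independent with a common law $\mu$, and they are independent of $G_{T_0}$. Both $T_0$ and $T_1-T_0$ have geometric tails, so (A1) holds.

The support of $\mu$ contains every $N_yN_z$. Since $f_1\ne f_2$, some quotient $(N_yN_z)(N_{y'}N_z)^{-1}$ is a positive diagonal matrix other than $I$. A finite invariant subset of $\PP(\C)$ must therefore consist of coordinate axes. But $N_yN_z$ has positive entries, so it maps neither axis to an axis. This proves (A2).

Let $\bar T=\E(T_1-T_0)$, and let $\varpi$ be the stationary vector of the chain. The likelihood of $Y_{-n+1},\ldots,Y_0$ is $(1,1)M_{Y_0}\cdots M_{Y_{-n+1}}\varpi$, which is comparable to the norm of the matrix product. The Shannon--McMillan--Breiman theorem and the ergodic theorem give $2n^{-1}\log\norm{G_n}\to\chi_*$ almost surely, with $\chi_*$ as in \eqref{eq:hchi}. Since $T_k/k\to\bar T$, we get $\chi=\bar T\chi_*$.

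For the entropy, take $n=2\lfloor\bar Tk/2\rfloor$. The matrices $g_k=G_{T_0}^{-1}G_{T_k}$ and $G_n$ determine each other once we know the sign of $T_k-n$ and two observation strings, of lengths $T_0$ and $|T_k-n|$. A random string over a finite alphabet has entropy at most a constant times one plus its mean length, and $\E|T_k-n|=o(k)$. Hence $H(g_k)=H(G_n)+o(k)$, and $h=\bar Th_*$.

By martingale convergence, the line through $(\Pi,1-\Pi)$ is the limit of $G_n\varpi$. It equals $G_{T_0}Z$, where $Z=\lim_kg_k\varpi$ is independent of $G_{T_0}$. The law of $Z$ is stationary, so it is $\nu$. Up to a smooth change of coordinate, $Q$ is thus a countable mixture of projective images of $\nu$. Theorem~\ref{thm:iid} gives the dimension of $Q$, its singularity when $h_*<\chi_*$, and its absolute continuity when $h_*>\chi_*$.

Finally, applying $g$ to a density multiplies its $L^q$ norm by at most $\norm g^{2(q-1)/q}$. Since $\E\norm{G_{T_0}}^{2(q-1)/q}<\infty$ for $q$ close to $1$, the density of $Q$ is in $L^q$ for some $q>1$.
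\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bsc}]
Put $a=(1-p)/p$ and $b=(1-\varepsilon)/\varepsilon$. In terms of the odds $z=\Pi/(1-\Pi)$, the two updates are
\[
z\longmapsto b^{\pm1}\,\frac{az+1}{z+a}.
\]
Let $\ell$ be a prime with $|a|_\ell=1$ and $|b|_\ell\ne1$. If $|z|_\ell\ne1$, the fraction has $\ell$-adic absolute value one, so the image of $z$ has absolute value $|b|_\ell^{\pm1}\ne1$. The value of a composition at $z=0$ therefore reveals the last map applied. Undoing that map and repeating shows that distinct strings of the same length give distinct maps. Hence $h_*=h_Y$. By \eqref{eq:hchi},
\[
h_*-\chi_*=3h_Y+\log\big(|1-2p|\,\varepsilon(1-\varepsilon)\big),
\]
and Theorem~\ref{thm:hmm} applies.
\end{proof}

\end{document}
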